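# Stuck Walks on Graphs of Bounded Degree and at Critical Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stuck walks are random walks that are repelled by their local time on the incident edges and attracted, with relative strength $\alpha$, by their local time one edge further away. Their localization has been studied on the integer line, away from a sequence of critical values of $\alpha$. We show that the velocity of the local time descends the potential that Savarino and Schnörr found behind assignment flows. We deduce that on every infinite connected graph of bounded degree, for every $\alpha>1/3$ outside a discrete set, the walk almost surely gets stuck on the support of a local minimizer of this potential. On the line we also determine the exact number of sites at every critical value, which settles a problem of Erschler, Tóth and Werner.

**Contents.** 1 Introduction · 2 Preliminaries · 3 A Potential for the Occupation Velocity · 4 Almost Sure Localization · 5 Critical Parameters on the Line · 6 Conclusion

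## 1 Introduction

Random walks that react to their own past are elementary models of trail formation and learning. Such a walk may end up on a finite set, although every step remains possible at all times. Describing one scenario often shows that this has positive probability. Almost sure statements are much harder, since every other scenario must be excluded. For vertex-reinforced walks, compare [Vol01, BT11] with [Tar04].

Erschler, Tóth and Werner [ETW12a, ETW12b] introduced *stuck walks* on $\mathbb Z$, in which repulsion competes with an attraction of strength $\alpha$. Put $\alpha_1=\infty$ and
$$\alpha_L=\Big(1+2\cos\frac{2\pi}{L+2}\Big)^{-1},\qquad L\ge2 .$$
They proved that the range is infinite for $\alpha\le1/3$, and that for $\alpha\in(\alpha_{L+1},\alpha_L)$ the walk is stuck on $L+2$ sites with positive probability. They conjectured that this probability is one. Kious [Kio16] proved that the number of sites is almost surely $L+2$ or $L+3$, and that it is $3$ if $\alpha>1$.

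These works leave two regimes untouched. The first is that of the *critical values* $\alpha=\alpha_{L+1}$. The concluding remarks of [ETW12a] ask whether $L+2$ sites are then impossible and $L+3$ sites possible, and [Kio16] lists the problem as open. The second is that of *other graphs*. It is noted in [ETW12b] that such walks can be defined on $\mathbb Z^d$, but the available proofs rely on the order of the line.

Our starting point comes from image labeling. Savarino and Schnörr [SS19] showed that the assignment flow, which is not a gradient flow in general, is driven by one if its weights are symmetric. One has to follow the softmax vector that steers the state, rather than the state. The resulting potential is a Dirichlet energy minus a squared norm. For a stuck walk the state is the local time, the softmax vector is its velocity, and the same potential appears.

**Contribution and Organization.** Section 2 defines the walk on an arbitrary graph of bounded degree. Section 3 shows that, from suitable states and with uniformly positive probability, the velocity passes through finitely many profiles of decreasing potential and stops at a local minimizer. Section 4 shows that such states occur infinitely often. This gives almost sure localization on all these graphs, including $\mathbb Z^d$, for $\alpha>1/3$ outside a discrete set (Theorem 4.3). The bound $1/3$ is optimal for this class, because it contains $\mathbb Z$. On the line the theorem specializes to the noncritical count conjectured in [ETW12a], and the excluded values are exactly the critical ones. Section 5 treats them: at $\alpha=\alpha_{L+1}$ the walk is almost surely stuck on exactly $L+3$ sites (Theorem 5.3). Section 6 states what remains open.

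From [ETW12a] we borrow the comparison with a confined walk and the idea of controlling it by its improbable steps. The last-exit argument is that of the Aldous–Broder construction [Ald90]. The descent resembles the improvement principle for fictitious play [MS97], and Lemma 5.1 uses a fluid limit as in [Dai95].

## 2 Preliminaries

### 2.1 Basic Notation

$G=(V,E)$ is an infinite connected simple graph with degrees at most $\bar d$. Distinct edges are *adjacent*, $e\sim f$, if they share a vertex. Connectedness of edge sets refers to this relation, and $\mathsf A$ denotes its adjacency matrix.

For a finite $I\subset E$, $V(I)$ is its set of vertices and $\partial I$ is the set of edges outside $I$ that are adjacent to it. Vectors on $I$ are extended by zero, and $\operatorname{osc}_I=\max_I-\min_I$. $B(x,r)$ is the set of edges with an endpoint within distance $r$ of $x$.

Positive constants $c,C$ may change from line to line. They depend only on $\bar d,\alpha,\beta$ unless we say otherwise.

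### 2.2 Stuck Walks on Graphs

Fix $\alpha>1/3$ and $\beta>0$, and set
$$\kappa=\frac{1-\alpha}{\alpha}\in(-1,2),\qquad b=2\alpha\beta,\qquad \Omega=\mathsf A-\kappa\,\mathrm{Id}.$$
At step $t\ge0$ the walk crosses the edge $e_t=\{X_t,X_{t+1}\}$. Let $\ell_t(e)$ count the crossings of $e$ before step $t$, and let $U_t=\Omega\ell_t$. The law of the walk is
$$\mathbb P(e_t=e\mid\mathcal F_t)=\frac{e^{bU_t(e)}}{\sum_{f\ni X_t}e^{bU_t(f)}},\qquad e\ni X_t,\tag{2.1}$$
where $\mathcal F_t=\sigma(X_0,\dots,X_t)$. On $\mathbb Z$ we write $j$ for the edge $\{j-1,j\}$ and call $\Delta_t(j)=U_t(j+1)-U_t(j)$ the *stream* at site $j$. Then
$$\alpha\Delta_t(j)=-\alpha\ell_t(j-1)+\ell_t(j)-\ell_t(j+1)+\alpha\ell_t(j+2),$$
so (2.1) is exactly the walk of [ETW12a].

We use throughout that $U(f)$ changes by at most $2$ per step and can decrease only when $f$ is crossed. Define
$$h_t=U_t(e_t),\qquad m_t=\max_{f\ni X_t}U_t(f),\qquad \xi_t=m_t-h_t .$$
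We call $h_t$ the *level* and $\xi_t$ the *regret* of step $t$. By (2.1),
$$\mathbb P(\xi_t=0\mid\mathcal F_t)\ge1/\bar d,\qquad \mathbb P(\xi_t\ge y\mid\mathcal F_t)\le\bar d\,e^{-by}.\tag{2.2}$$

The walk *confined* to a connected set $I$ follows (2.1) using only edges of $I$. Its regrets are computed within $I$ and also satisfy (2.2). Let
$$\rho_t=\sum_{f\ni X_t,\,f\notin I}e^{bU_t(f)}\Big/\sum_{f\ni X_t,\,f\in I}e^{bU_t(f)}$$
be the odds of leaving $I$. The probability of a path in $I$ equals its confined probability times $\prod_t(1+\rho_t)^{-1}$. Hence, for $T\le\infty$ and any set $\mathcal B$ of paths in $I$ with $T$ steps,
$$\mathbb P(\mathcal B)\ge\mathbb E^I\Big[\mathbf 1_{\mathcal B}\exp\Big(-\sum_{t<T}\rho_t\Big)\Big].\tag{2.3}$$

The next lemma is deterministic. It also holds for confined paths and arbitrary initial values $U_0$.

**Lemma 2.1.** *If $u<t$ is the last visit, up to time $t$, to an endpoint of $f$, then*
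$$U_t(f)\le m_u+1,\qquad U_t(f)\le U_t(e_u)+\xi_u+3.\tag{2.4}$$
*Moreover, let $s\le t$ and $f\ni X_s$, and let $\tau(x)$ be the last visit to $x$ up to time $t$. Then*
$$U_t(f)\le h_t+\sum_{x\in\{X_s,\dots,X_t\}}(\xi_{\tau(x)}+3).\tag{2.5}$$

*Proof.* We have $e_u\neq f$, and steps $u+1,\dots,t-1$ do not affect $f$. So $U_t(f)=U_u(f)+1\le h_u+\xi_u+1$. These steps do not cross $e_u$ either, so $U_t(e_u)\ge h_u-2$. This gives (2.4).

Now repeat the argument with $e_u$ in place of $f$. The times obtained are strictly increasing last visits, so they belong to distinct vertices. The iteration ends at an edge containing $X_t$, whose value is at most $h_t+\xi_t$. ∎

### 2.3 Perron Vectors

For a finite connected $I$, let $\Omega_I$ be the principal submatrix of $\Omega$. Let $\mu_I$ be its largest eigenvalue and $p_I>0$ the corresponding probability vector. We call $I$ *subcritical*, *critical* or *supercritical* if $\mu_I<0$, $\mu_I=0$ or $\mu_I>0$.

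**Lemma 2.2.** *If $\Omega_I$ has at most one positive eigenvalue, then $|I|\le k_*$. The constant $k_*$ is uniform in $\alpha\ge\alpha_0>1/3$.*

*Proof.* A shortest chain of adjacent edges in $I$ is an induced path for $\mathsf A$. If it has $k$ edges, the second eigenvalue of its matrix is $2\cos\frac{2\pi}{k+1}-\kappa$. This is positive for large $k$, because $\kappa<2$. By interlacing, $I$ has bounded diameter and hence bounded size. ∎

Let $k_0$ be the least integer such that all connected sets of $k_0$ edges are supercritical. Let $\mathcal P$ be the family of supercritical sets with at most $k_0$ edges. Every vertex lies in some member of $\mathcal P$.

Sets of bounded size have finitely many isomorphism types. Hence there is $c\in(0,1]$ with the following properties for all connected $I$ with $|I|\le k_0$.

- **(P1)** $p_I\ge c$ on $I$.
- **(P2)** If $I\in\mathcal P$, then $\langle p_I,U_t\rangle$ is nondecreasing. It increases by at least $c$ at every step with $X_t\in V(I)$.
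- **(P3)** Crossing an edge of $I$ lowers $\langle p_I,U_t\rangle$ by at least $c$ if $I$ is subcritical, and leaves it unchanged if $I$ is critical.

## 3 A Potential for the Occupation Velocity

If the walk were instantly in equilibrium on a finite set, its local time would grow with velocity $S=e^{bU}/\langle\mathbf 1,e^{bU}\rangle$. Differentiation would give
$$\dot S=b\,(\operatorname{Diag}S-SS^\top)\,\Omega S .$$
This is the $S$-flow of [SS19, Section 3.2]. It is the Fisher–Rao gradient descent of
$$J(S)=-\frac12\langle S,\Omega S\rangle=\frac12\sum_{\{e,f\}:\,e\sim f}(S_e-S_f)^2-\frac12\sum_e(n_e-\kappa)S_e^2,$$
where $n_e$ is the number of edges adjacent to $e$.

The walk has no such separation of time scales, so this computation is only a guide. We show instead that the Hessian of $J$ keeps the velocity near a profile (Section 3.2), and that a change of profile can be made to lower $J$ (Section 3.3).

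### 3.1 Profiles and Traps

Put $\lambda(S)=\langle S,\Omega S\rangle=-2J(S)$. A *profile* is a probability vector $S$ with finite connected support $I$ that minimizes $J$ among probability vectors on $I$ and has $\lambda(S)\ge0$. Then $\Omega S\equiv\lambda(S)$ on $I$, and $\langle z,\Omega z\rangle\le0$ for all $z\in\mathbb R^I$ with zero sum. The profile is *definite* if this inequality is strict for $z\ne0$.

The *drift* of $f\in\partial I$ is $\delta_S(f)=(\Omega S)(f)-\lambda(S)$. A *trap* is a definite profile all of whose drifts are negative. It is a strict local minimizer of $J$.

We call $\alpha$ *regular* for $G$ if:

- **(R1)** $\Omega_I$ is nonsingular whenever $I$ is finite and connected and $\Omega_I$ has at most one positive eigenvalue;
- **(R2)** no profile has a zero drift.

**Lemma 3.1.**

1. *Profiles have at most $k_*$ edges, and $J$ takes finitely many values on them.*
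2. *If $\alpha$ is regular, there are no critical sets and all profiles are definite.*
3. *If $\alpha$ is not regular, then $1/\alpha$ is an algebraic integer. Only finitely many such $\alpha$ exceed any given $\alpha_0>1/3$.*

*Proof.* (1) The matrix $\Omega_I$ is negative semidefinite on a hyperplane, so Lemma 2.2 applies. The minimal value of $J$ on $I$ depends only on $\mathsf A_I$.

(2) A critical set violates (R1). If $z$ has zero sum and $\langle z,\Omega z\rangle=0$, semidefiniteness makes $\Omega z$ constant on $I$. The constant equals $\langle S,\Omega z\rangle=0$, so $z=0$ by (R1).

(3) If (R1) fails, $\kappa$ is an eigenvalue of $\mathsf A_I$. Otherwise $S=\lambda\Omega_I^{-1}\mathbf 1$ with $\lambda\ne0$. A zero drift then means $\det\Omega_I=\langle \mathsf a,\operatorname{adj}(\Omega_I)\mathbf 1\rangle$ for some $0$–$1$ vector $\mathsf a$. In both cases $\kappa=1/\alpha-1$ is a root of a monic integer polynomial, taken from a finite list determined by $k_*$. ∎

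### 3.2 Fluctuations

Section 5 requires slightly more than definite profiles. Let $I$ be finite and connected, and let $S$ be a probability vector with support $H\subset I$ such that $\Omega S\equiv\lambda\ge0$ on $I$. We call $(S,I)$ *rigid* if:

- **(a)** for $z\in\mathbb R^I$ with zero sum, $Q(z):=-\langle z,\Omega z\rangle\ge0$, with equality exactly when $\Omega z$ is constant on $H$;
- **(b)** if $y\in\mathbb R^I$ is nonnegative and nonzero and $\Omega y$ is constant on $H$, then $y$ charges an edge at every vertex that lies on two or more edges of $I$.

A definite profile with its support is rigid, since in (b) the vector $y$ is then a multiple of $S$.

**Lemma 3.2.** *For every rigid pair there are $\eta,C>0$ with the following property. Consider a path in $I$ with $T\le\infty$ steps. Suppose $|U_0|\le A$ on $H$ and $U_0\le A$ on $I$, where $A\ge1$. Let $\phi\ge A$ be $\eta$-Lipschitz, and suppose $\xi_t\le\phi(t)$ for $t<T$. Then $z_t=\ell_t-\ell_0-tS$ satisfies*
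$$Q(z_t)^{1/2}+\operatorname{osc}_HU_t\le C\phi(t),\qquad t\le T.$$

*Proof.* Put $q_t=Q(z_t)^{1/2}$. By (a), $q_t$ is comparable to $\operatorname{osc}_H(\Omega z_t)$, and $|q_{t+1}-q_t|\le C$. On $I$ we have $\Omega z_t=U_t-U_0-\lambda t$. Therefore
$$q_{t+1}^2-q_t^2\le-2\big(h_t-\langle S,U_t\rangle\big)+CA,\qquad \max_HU_t-\langle S,U_t\rangle\ge cq_t-CA.\tag{3.1}$$
We prove $q_t\le\Gamma\phi(t)$ by induction, choosing $\Gamma$ first and $\eta\le1/2$ afterwards. Let $f\in H$ maximize $U_t$.

Suppose no endpoint of $f$ has been visited. Then $U_t(f)\le A$ and $\langle S,U_t\rangle\ge-A$. So $q_t\le CA$ by (3.1).

Otherwise apply (2.5). Vertices on a single edge of $I$ have zero regret. Let $x$ be any other vertex, with $\tau=\tau(x)<t$. The vector $\ell_t-\ell_{\tau+1}$ vanishes on the edges at $x$. By (b), compactness and the induction hypothesis,
$$t-\tau-1\le C(q_t+q_{\tau+1})\le C\Gamma\big(2\phi(t)+\eta(t-\tau)\big).$$
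If $C\Gamma\eta\le1/2$, this yields $\xi_\tau\le\phi(\tau)\le5\phi(t)$. Thus $U_t(f)-h_t\le C\phi(t)$, with $C$ independent of $\Gamma$.

By (3.1), there are $c_1,C_1$ independent of $\Gamma$ such that either $q_t\le C_1\phi(t)$ or $q_{t+1}^2\le q_t^2-c_1q_t$. In the first case $q_{t+1}\le\Gamma\phi(t+1)$ for large $\Gamma$. In the second case $q_{t+1}\le q_t-c_1/2$, which suffices if $\Gamma\eta\le c_1/2$. ∎

### 3.3 Descent

Given a finite edge set $B$, call the state at time $t$ *$(I,R)$-ready* if
$$X_t\in V(I)\qquad\text{and}\qquad\min_IU_t\ge\max_BU_t-R .$$

**Lemma 3.3.** *Let $S$ be a definite profile without zero drift. Let $I$ be its support and $B\supset I\cup\partial I$. For every $R$ there are $\varepsilon>0$ and $R'$, independent of $S$ and $B$, such that from any $(I,R)$-ready state the following holds with probability at least $\varepsilon$.*

1. *If $S$ is a trap, the walk stays in $I$ forever and $\ell_t=tS+O(\log t)$.*
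2. *Otherwise it reaches an $(I\cup\{f\},R')$-ready state, for some $f$ with $\delta_S(f)>0$.*

*Proof.* Restart time at $0$ and subtract a constant from $U$ so that $\max_BU_0=0$. For $f\in\partial I$ put $g_f=-U_0(f)\ge0$. Let $T$ be the minimum of $\lfloor g_f/\delta_S(f)\rfloor$ over the edges with positive drift, and $T=\infty$ for a trap. Put
$$w(t)=\min(t,T-t),\qquad \phi(t)=A+\tfrac2b\log(A+w(t)).$$
For large $A\ge R$, the function $\phi$ is $\eta$-Lipschitz. By (2.2), the confined walk then satisfies $\xi_t\le\phi(t)$ for all $t<T$ with probability at least $1/2$.

On this event Lemma 3.2 gives $\|z_t\|\le C\phi(t)$. Hence, for $e\in I$ and $f\in\partial I$,
$$U_t(e)=\lambda t+O(\phi(t)),\qquad U_t(f)=\lambda t-\big(g_f-\delta_S(f)t\big)+O(\phi(t)).$$
For $t\le T$ we have $g_f-\delta_S(f)t\ge cw(t)$, whichever sign the drift has. So $\rho_t\le\bar d\exp(C\phi(t)-cw(t))$, and $\sum_{t<T}\rho_t$ is bounded in terms of $A$ alone. By (2.3), the true walk follows such a path with probability at least $\varepsilon$. This proves (1).

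If $T<\infty$, then $U_T=\lambda T+O(A)$ on $I$ and on the edge $f$ that defines $T$. On $\partial I$ we have $U_T\le\lambda T+O(A)$. On the rest of $B$ we have $U_T\le0\le\lambda T$. This proves (2). The constants are uniform by Lemma 3.1(1). ∎

We call $t$ an *$(r,R)$-summit time* if the state is $(I,R)$-ready relative to $B=B(X_t,r)$, for some connected $I$ that is not subcritical and has $|I|\le k_0$.

**Proposition 3.4.** *Let $\alpha$ be regular. There is $r\ge k_0$ such that for every $R$ there is $\varepsilon>0$ with the following property. At any $(r,R)$-summit time, the conditional probability is at least $\varepsilon$ that the walk eventually stays on the support of a trap $S$, with $\ell_t=tS+O(\log t)$.*

*Proof.* Keep $B$ fixed and proceed in rounds. A round starts from an $(I,R)$-ready state with $I$ not subcritical.

Choose $S$ maximizing $\lambda$ on $I$. If $I$ is critical, take $S=p_I$. Otherwise $\lambda(S)>0$ and the support of $S$ is connected. Indeed, a splitting into nonadjacent parts of masses $\vartheta$ and $1-\vartheta$ would give $\lambda(S)\le(\vartheta^2+(1-\vartheta)^2)\lambda(S)$. So $S$ is a profile.

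The walk can reach a vertex of its support in at most $|I|$ steps along $I$. This has probability bounded below in terms of $R$, and it increases $R$ by at most $4|I|$. Now apply Lemma 3.3.

In case (1) we are done. In case (2), moving mass from $S$ to $f$ lowers $J$, because $\delta_S(f)>0$. So the profile of the next round has strictly smaller potential. By Lemma 3.1(1), the number of rounds is at most a constant $n_*$. Each round adds one adjacent edge, so $r=k_0+n_*+3$ suffices. ∎

## 4 Almost Sure Localization

It remains to produce summit times. On a graph with cycles, the walk may return at a low level next to edges that it left at a high level. We therefore weight each step exponentially in its level. Section 4.1 bounds the total weight by the weight of supercritical sets and of large regrets. Section 4.2 shows that without summit times this total stays bounded.

### 4.1 A Weighted Inequality

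Let $c$ be the constant of (P1)–(P3), and define
$$a_t=\max\{\langle p_I,U_t\rangle: I\in\mathcal P,\ X_t\in V(I)\}.$$
By (P2), $a_t\ge0$. Given $K$, put $T=\lceil4K/c\rceil$. Let $\chi_t=1$ if $e_t$ belongs to a critical set on which $|U_t-h_t|\le3T$, and $\chi_t=0$ otherwise. For regular $\alpha$ we have $\chi_t\equiv0$.

**Lemma 4.1.** *There is $c_0>0$ such that for all large $K$, all $\theta\in(0,1]$, every path and every $n$,*
$$\sum_{t<n}e^{\theta h_t}\le C_\theta\sum_{t<n}\chi_te^{\theta h_t}+C_\theta Ke^{\theta K}\sum_{t<n}\Big(e^{\theta a_t}+e^{\theta m_t}\mathbf 1_{\{\xi_t\ge c_0K\}}\Big).\tag{4.1}$$

*Proof.* Call $t$ *dominant* if $h_s\le h_t+\frac c2(t-s)$ for all $s\le t$. Given $t'$, a maximizer $t\le t'$ of $h_s+\frac c2s$ over $s\le t'$ is dominant, and $h_{t'}\le h_t-\frac c2(t'-t)$. Up to a factor $C_\theta$, it therefore suffices to sum over dominant steps.

Fix a dominant $t$, and define the integer $L$ by $h_t\in[L+K,L+K+1)$. If $L\le0$, then $e^{\theta h_t}\le e^{\theta(K+1)}e^{\theta a_t}$. So assume $L\ge1$, and write $E[u,t]=\{e_u,\dots,e_t\}$.

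Suppose $h\ge L$ on $[u,t]$, and let $I=E[u,t]$. Then $U_t\ge L-2$ on $I$. If $I$ is not supercritical, (P1) and (P3) give
$$\max_IU_u\ge\langle p_I,U_u\rangle\ge L-2+cK+c(t-u)\mathbf 1_{\{I\text{ subcritical}\}}.\tag{4.2}$$
An edge does not decrease before it is crossed, so dominance gives
$$\max_IU_u\le h_t+\tfrac c2(t-u).\tag{4.3}$$
Together these show that $t-u<T$ if $I$ is subcritical.

Let $s\le t$ be the largest time such that $h_s<L$, or $E[s,t]$ is supercritical, or $s=t-T$. It exists because $h_0=0$.

*Case 1: $h_s\ge L$ and $E[s,t]$ is supercritical.* By maximality of $s$, this set belongs to $\mathcal P$. Hence $a_t\ge L-2$.

*Case 2: $h_s\ge L$ and $E[s,t]$ is not supercritical.* Then $s=t-T$, so the set is critical. On it we have $L-2\le U_t\le h_t+3T$ by (4.3). Hence $\chi_t=1$.

*Case 3: $h_s<L$.* By (4.2) with $u=s+1$, some $f\in E[s+1,t]$ has $U_s(f)\ge L+cK-4>0$. So an endpoint of $f$ has been visited by time $s$. Let $v\le s$ be the last such visit. Let $v'\in[v,s]$ be the first time such that $h_{v'}<L$ or $E[v,v']$ is supercritical. At most $k_0$ vertices are visited during $[v,v']$.

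If $h_{v'}\ge L$, then $a_{v'}\ge L-2$ as in Case 1, and we put $u=v'$.

If $h_{v'}<L$, then $U_{v'}(f)-h_{v'}\ge cK-5$. By (2.5), some $u\in[v,v']$ has $\xi_u\ge c_0K$, where $c_0=c/(2k_0)$. Moreover $m_u\ge L-2$. For $u<v'$ this follows from $h_u\ge L$. For $u=v'$, consider the edge $e_{v'-1}$, or the edge $f$ if $v'=v$.

We charge $t$ to the pair $(u,L)$. Given this pair, there are at most $C$ choices for $f$, since $f$ lies within distance $k_0$ of $X_u$. The first visit to an endpoint of $f$ after time $u$ lies in $(s,t]$, and $t-s\le T$. So each pair is charged at most $CK$ times.

Summing $e^{\theta(L+K+1)}$ over $L\le a_u+2$, respectively over $L\le m_u+2$, gives (4.1). ∎

### 4.2 Summit Times

**Proposition 4.2.** *Suppose that there are no critical sets, or that $G=\mathbb Z$. For every $r\ge k_0$ there is $R$ such that almost surely there are infinitely many $(r,R)$-summit times.*

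*Proof.* Put $M_t=\max_{B(X_t,r)}U_t$. Let $\sum'$ denote summation over the times $t<n$ that are not summit times. Constants may depend on $r$ and $\theta$, but not on $K$ or $R$.

*Step 1.* We claim that
$${\sum}'e^{\theta a_t}\le Ce^{-c\theta R}\sum_{u<n}e^{\theta m_u}.\tag{4.4}$$
At a non-summit time, (P1) gives $a_t<M_t-cR$. Let $I$ attain $a_t$ and let $f$ attain $M_t$. Since $U_t(f)>0$, an endpoint of $f$ has been visited. By (2.4), $U_t(f)\le m^*(f)+1$, where $m^*(f)=\max\{m_u:u<n,\ X_u\in f\}$.

For fixed $(I,f)$, the values $a_t$ at such times are $c$-separated by (P2). They are smaller than $m^*(f)+1-cR$. So they contribute at most $Ce^{\theta(m^*(f)-cR)}$. Each $f$ occurs with boundedly many $I$, and $\sum_fe^{\theta m^*(f)}\le\bar d\sum_{u<n}e^{\theta m_u}$. This proves (4.4).

*Step 2.* Let $G=\mathbb Z$, $C_r=6(r+1)$ and $R\ge6T+2C_r$. We claim that
$${\sum}'\chi_te^{\theta h_t}\le{\sum}'e^{\theta a_t}+C\sum_{u<n}e^{\theta(m_u+C_r\xi_u)}\mathbf 1_{\{\xi_u\ge R/C_r\}}.\tag{4.5}$$
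Steps with $h_t\le0$ are covered by the first sum on the right. Otherwise let $I\ni e_t$ be the critical interval in the definition of $\chi_t$. Then $M_t>h_t+R/2$. The edge $f$ attaining $M_t$ lies outside $I$, say to the left, and one of its endpoints has been visited.

Among the last visits to the at most $r+1$ sites from the right endpoint of $f$ to $X_t$, let $u$ have the largest regret. Put $\Sigma=(r+1)(\xi_u+3)$. Applying (2.4) at each of these sites gives $R/2<M_t-h_t\le\Sigma$. It also gives $|U_t-h_t|\le\Sigma$ on all edges from $f$ to $X_t$, and $m_u\ge h_t-\Sigma-1$. In particular $\xi_u\ge R/C_r$ and $3\Sigma\le C_r\xi_u$.

Let $I'\in\mathcal P$ consist of $I$ and its left neighbor. Then
$$h_t\le\langle p_{I'},U_t\rangle+\Sigma,\qquad\langle p_{I'},U_t\rangle\le m_u+2\Sigma+1.$$
For fixed $u$ there are boundedly many choices of $I'$. For each, the values $\langle p_{I'},U_t\rangle$ are $c$-separated by (P2). Summing the geometric series gives (4.5).

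*Step 3.* Fix $n_0$, and let $\sigma$ be the first summit time from $n_0$ on. Put $\nu=n\wedge\sigma$ and $Z=\sum_{t<\nu}e^{\theta m_t}$. Since $m_t$ and $\{t<\nu\}$ are $\mathcal F_t$-measurable, (2.2) gives
$$\mathbb EZ\le\bar d\;\mathbb E\sum_{t<\nu}e^{\theta h_t}.$$
We estimate the right-hand side by (4.1), with $\theta=\min\{1,\,bc_0/2,\,b/(2C_r)\}$.

By (2.2), the terms with $\xi_t\ge c_0K$ contribute at most $CKe^{-bc_0K/2}\,\mathbb EZ$. Fix $K$ so that this is at most $\frac14\mathbb EZ$. The remaining terms with $t<n_0$ are bounded by a constant $C(n_0)$. By (4.4), (4.5) and (2.2), the remaining terms with $t\ge n_0$ contribute at most $\frac14\mathbb EZ$ once $R$ is large. This choice of $R$ does not depend on $n_0$ or $n$.

As $\mathbb EZ<\infty$, we obtain $\mathbb EZ\le2C(n_0)$ for all $n$. Finally, $a_t\ge0$ and (4.4) give $\nu-n_0\le CZ$. Hence $\mathbb E\sigma<\infty$. ∎

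### 4.3 Main Result and Example

**Theorem 4.3.** *Let $G$ be an infinite connected graph of bounded degree. Let $\beta>0$, and let $\alpha>1/3$ be regular for $G$. Almost surely there is a trap $S$ such that the walk eventually crosses only edges of the support of $S$, and*
$$\ell_t=tS+O(\log t).$$
*In particular, the range is finite. Every trap occurs with positive probability.*

*Proof.* Let $\mathcal A$ be the event in the first assertion. By Propositions 3.4 and 4.2, almost surely $\mathbb P(\mathcal A\mid\mathcal F_t)\ge\varepsilon$ for infinitely many $t$. Lévy's zero–one law gives $\mathbb P(\mathcal A)=1$.

Given a trap with support $I$, follow any finite path to $V(I)$. The resulting state is $(I,R)$-ready for some $R$, so Lemma 3.3(1) applies. ∎

**Example 4.4.** Let $G=\mathbb Z^d$ and $\alpha>1$, so that $-1<\kappa<0$. Two nonadjacent edges give two positive eigenvalues. Hence profiles are supported on edges with a common vertex, as in Bomze's description of maximal cliques [Bom97]. On $k$ such edges, $\Omega_I$ has the nonzero eigenvalues $k-1-\kappa$ and $-1-\kappa$, and the profile is uniform.

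For $k=1$ all drifts equal $1+\kappa$. For $k\ge2$ the drift is $(1+\kappa)/k>0$ at the center and $(2+\kappa-k)/k<0$ elsewhere. So $\alpha$ is regular, and the walk is almost surely stuck on one vertex and its $2d$ neighbors.

## 5 Critical Parameters on the Line

Now let $G=\mathbb Z$. Write $\kappa=2\cos\omega$ with $\omega\in(0,2\pi/3)$, and put $N=2\pi/\omega>3$. Then $\alpha=\alpha_L$ corresponds to $N=L+2$. For integer $N$ the descent ends at a profile with two zero drifts, and the two neighboring edges compete. We show that only one of them survives.

### 5.1 Profiles

On the interval of edges $I=[1,k]$, the eigenvalues of $\Omega_I$ are $2\cos\frac{\pi i}{k+1}-2\cos\omega$, $1\le i\le k$. Let $k+1<N$. A vector $x$ on $I$ with $\Omega x$ constant on $I$ is a constant plus a sinusoid of frequency $\omega$, and it vanishes at $0$ and $k+1$. It is therefore a multiple of
$$s_j=\cos\omega\Big(j-\frac{k+1}2\Big)-\cos\frac{\omega(k+1)}2,$$
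which is positive on $I$ (compare [ETW12a]). By this uniqueness, profiles on $I$ are definite. At either neighboring edge, $\Omega(s\mathbf 1_I)$ exceeds its value on $I$ by
$$-s_{-1}=2\sin\frac\omega2\,\sin\frac{\pi(k+2)}N.\tag{5.1}$$
This has the sign of $N-k-2$.

If $N$ is not an integer, these formulas show that $\alpha$ is regular and that the traps have exactly $\lfloor N\rfloor$ sites.

From now on let $N\ge4$ be an integer, and put $H=[1,N-2]$ and $W=[1,N-1]$. Normalize the above vector on $H$ to $\bar s$ with $\bar s_1=\bar s_{N-2}=1$. By (5.1), $\Omega\bar s$ is the indicator function of $[0,N-1]$. Summation by parts gives, for every $x\in\mathbb Z$,
$$\sum_{j=1}^{N-2}\bar s_j\,\Delta_t(x+j)=\ell_t(x+N)-\ell_t(x).\tag{5.2}$$

Let $S$ be the probability vector proportional to $\bar s$. We check that $(S,W)$ is rigid. The matrix $\Omega_W$ has one positive eigenvalue, and vectors of zero sum are $\Omega$-orthogonal to $S$. So $Q\ge0$, with equality exactly when $\Omega z$ is constant on $W$. By (5.2), applied to $z$ in place of $\ell_t$, this is equivalent to constancy on $H$. Condition (b) holds because a constant plus a sinusoid, unless it is zero, cannot vanish at three points $0,j,j+1$ that are distinct modulo $N$.

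### 5.2 Tail Estimates

Consider the walk confined to $W$. Start it at time $0$ from an $(H,R)$-ready state with $B\supset[-1,N]$, and put
$$D_t=\max_{1\le j\le N-3}|\Delta_t(j)|,\qquad\gamma_+=\ell_0(0)-\ell_0(N),\qquad\gamma_-=\ell_0(N-1)-\ell_0(-1).$$
Constants may now depend on $R$, but not otherwise on the initial state. By (5.2) and readiness,
$$\Delta_t(N-2)=-\gamma_++O(D_t),\qquad\gamma_+\ge-C.\tag{5.3}$$

**Lemma 5.1.**

1. *There is $A$ such that, for all $s<t$, the probability that $D_u>A$ for at least half of the $u\in[s,t)$ is at most $Ce^{-c(t-s)}$.*
2. *For every $\theta>0$, $\sup_t\mathbb E^We^{\theta D_t}\le C_\theta$.*

*Proof.* (1) Let $A_0\ge R+1$ and $\zeta_v=(\xi_v-A_0)^+$. Apply Lemma 3.2 with
$$\phi(u)=A_0+\max_{v<t}(\zeta_v-\eta|u-v|)^+.$$
It gives $D_u\le A:=CA_0$, unless $|u-v|<\zeta_v/\eta$ for some $v<t$. The number of exceptional $u\in[s,t)$ is at most
$$1+\max_{v<s}\big(\zeta_v/\eta-(s-v)\big)^++\sum_{s\le v<t}\big(\mathbf 1_{\{\zeta_v>0\}}+2\zeta_v/\eta\big).$$
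By (2.2), the maximum has a uniform exponential tail. The conditional exponential moments of order $b\eta/4$ of the summands tend uniformly to $1$ as $A_0\to\infty$. For large $A_0$, the exponential Markov inequality gives (1).

(2) We first prove a deterministic claim. *For every $M$ there is $\epsilon>0$ such that, for large $y$, a path leading from $D\le A$ to $D\ge y$ in at most $My$ steps has at least $\epsilon y$ steps of regret at least $\epsilon y$.*

Otherwise take counterexamples with $y\to\infty$ and $\epsilon\to0$. Divide time, local time increments and streams by $y$, and pass to a subsequence. We obtain Lipschitz limits $\bar\ell$ of the local time increments and $\bar\Delta_j$ of the stream increments, $1\le j\le N-2$. The initial streams tend to $0$ for $j\le N-3$. By (5.3), the one at $N-2$ tends to a value in $[-\infty,0]$.

Crossings of an edge alternate in direction. Hence edge $j$ is *idle*, meaning $\dot{\bar\ell}(j)=0$, while the limiting stream at $j$ is positive. Likewise edge $j+1$ is idle while that stream is negative.

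We show $\bar\Delta_i\ge0$ by induction on $i$. Consider a time with $\bar\Delta_i<0$, so that edge $i+1$ is idle. Let $k\in[1,i]$ be minimal with $\bar\Delta_k=\dots=\bar\Delta_{i-1}=0$. Then edge $k-1$ is idle, because $k=1$ or $\bar\Delta_{k-1}>0$.

A Lipschitz function has zero derivative almost everywhere on its zero set. So at almost every such time, $\Omega\dot{\bar\ell}$ is constant on $[k,i]$. On this interval of at most $N-2$ edges, $\dot{\bar\ell}$ is then a nonnegative multiple of the vector $s$ of Section 5.1. By (5.1), $\dot{\bar\Delta}_i\ge\dot{\bar\ell}(i+2)\ge0$. Therefore $\bar\Delta_i$ never becomes negative.

By (5.2), $\sum_j\bar s_j\bar\Delta_j=0$. So all $\bar\Delta_j$ vanish. This contradicts $D\ge y$ and proves the claim.

Now fix $M$. By (1) and $D_0\le A$, some $u\in[(t-My)^+,t]$ has $D_u\le A$, except with probability $Ce^{-cMy}$. The claim and (2.2) give, for large $y$,
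$$\mathbb P^W(D_t\ge y)\le Ce^{-cMy}+2^{My+1}\big(2e^{-b\epsilon y}\big)^{\epsilon y}.$$
Since $M$ is arbitrary, (2) follows. ∎

### 5.3 The Number of Sites

**Proposition 5.2.** *From any $(H,R)$-ready state with $B\supset[-1,N]$, the walk gets stuck on exactly $N$ sites with probability at least $\varepsilon(R)>0$.*

*Proof.* By reflection we may assume $\gamma_-\ge\gamma_+$. Consider the walk confined to $W$, and put $n_t=\ell_t-\ell_0$.

By (5.2) with $x=-1$, the odds of leaving at site $0$ are
$$e^{-b\Delta_t(0)}\le\exp\big(-b\gamma_--bn_t(N-1)+CD_t\big).$$
To be at site $N-1$ at time $t+1$, the walk must take a step of conditional probability at most $e^{b\Delta_t(N-2)}$. The conditional expectation of the odds of leaving there is thus at most
$$Ce^{b(U_t(N)-U_t(N-2))}\le C\exp\big(-bn_t(1)+CD_t\big).$$
Here we used (5.2) with $x=1$, (5.3), and $U_0(N)-U_0(N-2)\le R$.

Put $q=\min(1,e^{-b\gamma_+})$. Suppose $D_u\le A$. By (5.3), within the next $N$ steps edge $N-1$ is crossed with conditional probability at least $cq$, and edge $1$ with conditional probability at least $c$.

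By Lemma 5.1(1), at least $t/(2N)-2$ disjoint trials of this kind are completed before time $t$, except with probability $Ce^{-ct}$. Hence
$$\mathbb E^We^{-2bn_t(N-1)}\le Ce^{-cqt},\qquad\mathbb E^We^{-2bn_t(1)}\le Ce^{-ct}.\tag{5.4}$$
The Cauchy–Schwarz inequality, Lemma 5.1(2) and $\gamma_-\ge\gamma_+\ge-C$ now give
$$\mathbb E^W\sum_t\rho_t\le C\big(e^{-b\gamma_-}/q+1\big)\le C.$$
By (5.4), the confined walk almost surely crosses both end edges of $W$ infinitely often. The assertion follows from (2.3) and Jensen's inequality. ∎

**Theorem 5.3.** *Let $G=\mathbb Z$, $\beta>0$ and $\alpha>1/3$. Almost surely the range is finite and exactly $\lfloor2\pi/\omega\rfloor$ sites are visited infinitely often. In particular, at the critical value $\alpha=\alpha_{L+1}$, $L\ge1$, the walk is almost surely stuck on exactly $L+3$ sites.*

*Proof.* If $N$ is not an integer, this is Theorem 4.3 together with Section 5.1.

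Let $N$ be an integer. Then $k_0=\lfloor N/2\rfloor\le N-2$, and Proposition 4.2 provides infinitely many summit times. From such a time, run the rounds of Proposition 3.4, with $r$ as chosen there. Every profile with fewer than $N-2$ edges is definite and has positive drifts, by (5.1). So Lemma 3.3(2) applies until the profile has $N-2$ edges.

With uniformly positive probability, we thus reach a translate of an $(H,R')$-ready state. Proposition 5.2 and Lévy's zero–one law complete the proof. ∎

## 6 Conclusion

Following the velocity of the local time turns the localization of stuck walks into a finite descent of the potential of [SS19]. For $\alpha>1/3$ its concave term dominates along every long path, which bounds the size of all profiles. This gave almost sure localization on all graphs of bounded degree at regular parameters. With an additional analysis of the neutral profiles, it gave the exact number of sites on the line for every $\alpha>1/3$.

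Three questions are not settled here.

- **Weaker attraction.** On $\mathbb Z^d$, supercritical sets exist as soon as $\alpha>1/(4d-1)$, which suggests localization down to this value. Our proof does not reach $\alpha\le1/3$, because subcritical sets are then unbounded.
- **Exceptional parameters.** We handle the nonregular values only on the line. On other graphs, finiteness of the range at these values remains open.
- **Longer interactions.** Lemma 2.1 uses that a crossing raises only adjacent edges. The kernels of longer range proposed in [ETW12a] require a substitute for it.
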